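\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}{Lemma}

\newenvironment{prf}[1][Proof]{\noindent{\bf #1.} }{\hfill{\vrule height6pt width6pt depth0pt}\medskip\par}

\numberwithin{equation}{section}

\begin{document}

\title{Sharp Square Function Estimate for the Cone and Logarithmic Local Smoothing in $2+1$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec-intro}

Let $N\ge 4$ and $\phi_j=2\pi j/N$ for $0\le j<N$. We cover the truncated light cone in $\bR^2\times\bR$ by the planks
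$$\theta_j=\Big\{(\xi,\tau):\ \tfrac12\le|\xi|\le2,\ \big|\tau-|\xi|\big|\le N^{-2},\ |\arg\xi-\phi_j|\le \tfrac{2\pi}{N}\Big\},$$
where angles are taken modulo $2\pi$. The subject of this paper is the least constant $\fS(N)$ such that
\begin{equation}\label{eq-sq}
\Big\|\sum_j f_j\Big\|_{L^4(\bR^3)}\le \fS(N)\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^4(\bR^3)}
\end{equation}
for all $f_j\in L^4$ with spectrum (Fourier support) in $\theta_j$.

For the circle in the plane, the analogue of \eqref{eq-sq} holds with a constant independent of $N$ (see \cite{Fe73}, \cite{Co79}). For the cone, Mockenhaupt \cite{Mo93} improved the trivial bound $N^{1/2}$ to $N^{1/4}$. The exponent was lowered by Bourgain \cite{Bo95}, Tao--Vargas \cite{TV00} and, following Wolff \cite{Wo00}, by Garrig\'os--Seeger \cite{GS09}, among others. Finally Guth, Wang and Zhang \cite{GWZ20} proved by induction on scales that
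$$\fS(N)\le C_\ep N^\ep\quad\mbox{for every }\ep>0 .$$
By the argument of \cite{MSS92}, this gives Sogge's local smoothing conjecture \cite{So91} in $2+1$ dimensions: at frequency $\la$, the wave propagator maps $L^4_x$ to $L^4_{t,x}$ on a unit time interval with a loss of $\la^\ep$.

There has been much progress in higher dimensions. After \cite{BD15} and \cite{GHLW}, a proof of Sogge's conjecture in all dimensions has been announced in \cite{OAI} (see \cite{XW} for an exposition, and \cite{Te} for the square function in $\bR^4$). There too the estimate at the critical exponent is stated with a loss of $\la^\ep$.

Some loss is necessary, but the known examples force only a logarithm. For several planar problems the upper bounds are logarithmic as well, see \cite{Co79} and \cite{CS} for multipliers and \cite{GMW24} for decoupling. For the cone we know of no earlier bound by any power of $\ln N$. This leaves the following question.
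\begin{center}
\bf What is the true order of growth of $\fS(N)$?
\end{center}

Part of our argument has a parallel in the work of Wang and Fang \cite{WF07} on radial quasilinear waves. They sum a wave packet over all its rotations to form a ``radial'' wave packet. Using the two-point estimate of Smith and Tataru \cite[Proposition 9.2]{ST05}, they count the rotated packets through two given points, and obtain a critical Strichartz estimate with only a logarithmic loss. The same two-point count appears here on the Fourier side, for the rotated planks $\theta_j$. It shows that each dyadic angle is paid for only once, and the radial wave packet turns out to be an extremal example. The count does not control the interaction at a single angle. For this we use an exact identity: the overlapping quadruples of planks alternate around the cone, and so they cancel in pairs in the $L^2$ norm of the signed area of the polygon with sides $f_0,f_1,\dots$. No induction on scales is used, and the result of \cite{GWZ20} is not assumed.

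Our first theorem answers the question.

\begin{thm}[Sharp Square Function Estimate]\label{thm-sq}
There is an absolute constant $C$ such that for all $N\ge4$,
$$C^{-1}(\ln N)^{1/4}\le \fS(N)\le C(\ln N)^{1/4}.$$
\end{thm}

It follows that the loss in local smoothing at the critical exponent is logarithmic. We write $|D|=\sqrt{-\Delta_x}$.

\begin{thm}[Logarithmic Local Smoothing]\label{thm-ls}
Let $\la\ge2$, and let $g\in L^4(\bR^2)$ have spectrum in $\{\la/2\le|\xi|\le2\la\}$. Then
\begin{equation}\label{eq-ls}
\|e^{it|D|}g\|_{L^4(\bR^2\times[-1,1])}\le C(\ln\la)^{1/2}\|g\|_{L^4},
\end{equation}
and the factor $(\ln\la)^{1/2}$ cannot be replaced by $o((\ln\la)^{1/4})$. Moreover, for $\gamma>3/4$ and every Schwartz function $g$,
\begin{equation}\label{eq-lsglobal}
\|e^{it|D|}g\|_{L^4(\bR^2\times[-1,1])}\le C_\gamma\|\ln^\gamma(e+|D|^2)g\|_{L^4}.
\end{equation}
\end{thm}

We do not determine the best power of $\ln\la$ in \eqref{eq-ls}; the theorem places it in $[\frac14,\frac12]$. For the cone multiplier, Theorem \ref{thm-ls} allows a logarithmic vanishing on the cone in place of the usual power $(\tau-|\xi|)_+^\ep$.

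\begin{coro}[Cone Multiplier]\label{coro-cone}
Let $\beta\in C_c^\infty(\frac12,2)$, $\rho\in C_c^\infty(-\frac12,\frac12)$ and $\gamma>3/2$. Then
$$\beta(|\xi|)\,\rho(\tau-|\xi|)\,\big|\ln(\tau-|\xi|)\big|^{-\gamma}\,{\bf 1}_{\{\tau>|\xi|\}}$$
is a Fourier multiplier of $L^p(\bR^3)$ for $4/3\le p\le4$.
\end{coro}

The identity depends only on convexity. It therefore also gives an estimate which needs no smoothness, no lower bound for the curvature, no truncation of the cone and no condition on the sizes of the sectors.

\begin{thm}[Arbitrary Convex Cones]\label{thm-convex}
Let $\Gamma$ be the boundary of a strictly convex body in $\bR^2$, and let $\Gamma_0,\dots,\Gamma_{N-1}$ be disjoint closed arcs of $\Gamma$. Suppose that the spectrum of $f_j\in L^4(\bR^3)$ is a compact subset of
$$\Omega_j=\{(\tau y,\tau):\ \tau>0,\ y\in\mathrm{conv}\,\Gamma_j\}.$$
Then
$$\Big\|\sum_j f_j\Big\|_{L^4}\le\big(1+2\lceil\log_2N\rceil^2\big)\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^4}.$$
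\end{thm}

The main step towards Theorem \ref{thm-sq} is a bilinear estimate with no loss at all. For a set $I$ of indices put
$$f_I=\sum_{j\in I}f_j,\qquad S_I=\Big(\sum_{j\in I}|f_j|^2\Big)^{1/2},$$
and write $I>J$ if every element of $I$ exceeds every element of $J$. Let $d(a,b)$ be the distance from $a-b$ to $N\bZ$. We call $\Lambda\subset\{0,\dots,N-1\}$ \emph{sparse} if $d(a,b)\ge K$ for distinct $a,b\in\Lambda$. Here $K$ is a large absolute constant, fixed in Section \ref{sec-overlap}.

\begin{thm}[Bilinear Estimate]\label{thm-bil}
Let $f_j\in L^4$ have spectrum in $\theta_j$. If $I>J$ and $I\cup J$ is sparse, then
\begin{equation}\label{eq-bil}
\|f_If_J\|_{L^2}\le\sqrt2\,\|S_I\|_{L^4}\|S_J\|_{L^4}.
\end{equation}
In addition, with an absolute constant $C$,
\begin{equation}\label{eq-dec}
\Big\|\sum_{j=0}^{N-1} f_j\Big\|_{L^4}\le C\Big(\sum_{j=0}^{N-1}\|f_j\|_{L^4}^2\Big)^{1/2}.
\end{equation}
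\end{thm}

We fix some more notation. When $I$ is the whole index set under consideration we write $f$ and $S$ for $f_I$ and $S_I$. Note that $\sum_I\|S_I\|_4^4\le\|S\|_4^4$ for any family of disjoint sets $I$. A dyadic interval of indices is a set $[m2^k,(m+1)2^k)\cap\bZ$ with $k\ge0$, and $|I|$ is its cardinality. We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $e(\phi)=(\cos\phi,\sin\phi)$, $e^\perp(\phi)=e(\phi+\frac\pi2)$, $e_j=e(\phi_j)$ and $e_j^\perp=e^\perp(\phi_j)$. Constants in $\lesssim$ and $\simeq$ are independent of $N$, $\la$ and the functions being estimated.

The plan of the paper is the following. In Section \ref{sec-area} we prove the area identity and Theorem \ref{thm-convex}. In Section \ref{sec-ls} we reduce the upper bounds in Theorem \ref{thm-ls}, and Corollary \ref{coro-cone}, to Theorem \ref{thm-sq} and one overlap estimate. In Section \ref{sec-sq} we reduce Theorem \ref{thm-bil} and the upper bound in Theorem \ref{thm-sq} to two more overlap estimates. All three are proved in Section \ref{sec-overlap}. The lower bounds come from radial wave packets and are proved in Section \ref{sec-radial}.

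\section{Area Identity and Convex Cones}\label{sec-area}

In this section $(f_j)$ is a finite family of functions in $L^4(\bR^3)$, indexed by integers. Put
$$[a,b,c,d]=\int f_a\overline{f_b}f_c\overline{f_d},\qquad \Pi(a,b,c,d)=(a-b)(b-c)(c-d)(d-a).$$
Thus $\Pi=0$ if and only if $\{a,c\}$ meets $\{b,d\}$. Otherwise $\Pi<0$ if exactly one of $b,d$ lies between $a$ and $c$, and $\Pi>0$ if both or neither do. We say that the family has the \emph{crossing property} if
$$[a,b,c,d]=0\quad\mbox{whenever }\Pi(a,b,c,d)>0 .$$
This property is preserved when the $f_j$ are multiplied by complex constants. Define
$$\cA=\sum_{a>b}\im(f_a\overline{f_b}),\qquad R_a=\sum_c\sgn(a-c)f_c,$$
with $\sgn0=0$. At each point, $\cA$ is twice the signed area of the closed polygon whose vertices are $0$ and the partial sums of $\sum f_j$.

\begin{lem}[Area identity]\label{lem-area}
If the family has the crossing property, then
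\begin{equation}\label{eq-area}
4\int\cA^2=2\sum_a\int|f_a|^2|R_a|^2-\sum_{a\ne c}\int|f_a|^2|f_c|^2 .
\end{equation}
\end{lem}

\begin{prf}
Since $2i\cA=\sum_{a,b}\sgn(a-b)f_a\overline{f_b}$, we have
$$4\int\cA^2=\sum_{a,b,c,d}w(a,b,c,d)\,[a,b,c,d],\qquad w(a,b,c,d)=\sgn(a-b)\sgn(d-c).$$
The terms with $\Pi>0$ vanish. Exchanging $b$ and $d$ changes neither $[a,b,c,d]$ nor $\Pi$, while
$$w(a,b,c,d)\,w(a,d,c,b)=\sgn\Pi(a,b,c,d).$$
Hence the terms with $\Pi<0$ cancel in pairs.

If $\Pi=0$ and $w\ne0$, then $a=d$ or $b=c$. The terms with $a=d$ add up to $\sum_a\int|f_a|^2|R_a|^2$, and so do the terms with $b=c$. The terms with both $a=d$ and $b=c$ have now been counted twice, and they add up to the last sum in \eqref{eq-area}.
\end{prf}

We need two more observations. First, let $I>J$. For $|\omega|=1$ let $\cA(\omega)$ be the function $\cA$ for the family consisting of $\omega f_a$, $a\in I$, and $f_b$, $b\in J$. Only the cross terms depend on $\omega$, so
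$$\cA(\omega)-\cA(-\omega)=2\im(\omega f_I\overline{f_J}).$$
Taking $\omega=1$ and $\omega=i$, we get
\begin{equation}\label{eq-polar}
\|f_If_J\|_2\le\sqrt2\max_{|\omega|=1}\|\cA(\omega)\|_2 .
\end{equation}
Second, if $a>b>d>c$ then $\Pi(a,b,c,d)>0$. So the crossing property implies
\begin{equation}\label{eq-orth}
f_{I_1}\overline{f_{J_1}}\ \perp\ f_{I_2}\overline{f_{J_2}}\ \mbox{ in }L^2\quad\mbox{whenever }I_1>J_1>I_2>J_2 .
\end{equation}

\begin{prf}[Proof of Theorem \ref{thm-convex}]
Number the arcs in cyclic order. If $\Pi(a,b,c,d)>0$, there are two points of $\Gamma$, lying in gaps between the arcs, which separate $\Gamma_a\cup\Gamma_c$ from $\Gamma_b\cup\Gamma_d$ on $\Gamma$. By strict convexity, the line through these points separates the two sets strictly. Thus some linear form on $\bR^3$ is positive on $\Omega_a\cup\Omega_c$ and negative on $\Omega_b\cup\Omega_d$. The $L^2$ functions $f_af_c$ and $f_bf_d$ then have disjoint spectra, and the crossing property holds.

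Let $n=\lceil\log_2N\rceil$, and add zero functions so that the indices are $0,\dots,2^n-1$. Let $\kappa$ be the least constant such that
$$\Big\|\sum c_jf_j\Big\|_4\le\kappa\Big\|\Big(\sum|c_jf_j|^2\Big)^{1/2}\Big\|_4\quad\mbox{for all }c_j\in\mathbb C .$$
It is finite by the Cauchy--Schwarz inequality. The estimates below apply to every family $(c_jf_j)$, which we again denote by $(f_j)$.

The function $R_a$ is a sum of $n$ terms $\pm f_I$, with one dyadic interval $I$ of each length $2^k$, $0\le k<n$. Therefore
$$\big\|\sup_a|R_a|\big\|_4\le\sum_{k=0}^{n-1}\Big(\sum_{|I|=2^k}\|f_I\|_4^4\Big)^{1/4}\le n\kappa\|S\|_4 .$$
By \eqref{eq-area} and H\"older's inequality, $\|\cA\|_2\le2^{-1/2}n\kappa\|S\|_4^2$. Let $I^+>I^-$ be the halves of a dyadic interval $I$. We apply the last bound to the families in \eqref{eq-polar} and obtain
$$\|f_{I^+}f_{I^-}\|_2\le n\kappa\|S_I\|_4^2 .$$
Now write
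$$|f|^2=S^2+2\re\sum_{k=1}^n\sum_{|I|=2^k}f_{I^+}\overline{f_{I^-}} .$$
By \eqref{eq-orth}, each inner sum has $L^2$ norm at most $n\kappa\|S\|_4^2$. Hence $\kappa^2\le1+2n^2\kappa$, and so $\kappa\le1+2n^2$.
\end{prf}

\section{Local Smoothing for the Wave Equation}\label{sec-ls}

Here we reduce \eqref{eq-ls}, \eqref{eq-lsglobal} and Corollary \ref{coro-cone} to the square function estimate.

\subsection{Estimate at Unit Frequency}

All three follow from the next statement.

\begin{prop}\label{prop-unit}
If $g\in L^4(\bR^2)$ has spectrum in $\{1/2\le|\xi|\le2\}$ and $T\ge2$, then
\begin{equation}\label{eq-unit}
\int_{-T}^T\|e^{it|D|}g\|_4^4\,dt\lesssim T(\ln T)^2\|g\|_4^4 .
\end{equation}
\end{prop}

Indeed, \eqref{eq-ls} is \eqref{eq-unit} with $T=\la$, after scaling. For \eqref{eq-lsglobal}, put $G=\ln^\gamma(e+|D|^2)g$, and let $g_k$, $G_k$, $k\ge0$, be the inhomogeneous Littlewood--Paley pieces of $g$ and $G$. Then $\|g_k\|_4\lesssim\langle k\rangle^{-\gamma}\|G_k\|_4$. Also $\sum\|G_k\|_4^4\lesssim\|G\|_4^4$, by interpolation between $L^2$ and $L^\infty$. We use the Littlewood--Paley inequality, then \eqref{eq-ls} for $k\ge1$ and Mikhlin's theorem for $k=0$. Since $\gamma>3/4$, this gives
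$$\|e^{it|D|}g\|_{L^4(\bR^2\times[-1,1])}^2\lesssim\sum_k\langle k\rangle^{1-2\gamma}\|G_k\|_4^2\lesssim\|G\|_4^2 .$$

\begin{prf}[Proof of Corollary \ref{coro-cone}]
Let $\varphi\in C_c^\infty(\bR)$, $\la\ge2$ and $m(\xi,\tau)=\beta(|\xi|)\varphi(\la(\tau-|\xi|))$. Then
$$m(D)F(\cdot,t)=\la^{-1}\int\check\varphi(s/\la)\,e^{is|D|}\beta(|D|)F(\cdot,t-s)\,ds .$$
By H\"older's inequality, and by \eqref{eq-unit} with $T=2^l\la$, $l\ge0$,
$$\|m(D)F\|_4^4\lesssim\la^{-1}\iint|\check\varphi(s/\la)|\,\|e^{is|D|}\beta(|D|)F(\cdot,t)\|_4^4\,ds\,dt\lesssim(\ln\la)^2\|F\|_4^4 .$$
The multiplier in the corollary has the form $\sum_{k\ge1}k^{-\gamma}\beta(|\xi|)\varphi_k(2^k(\tau-|\xi|))$, with $\varphi_k$ bounded in $C_c^\infty$. Its norm on $L^4$ is thus $\lesssim\sum k^{1/2-\gamma}<\infty$. Duality and interpolation give the other $p$.
\end{prf}

\subsection{Reduction to Square Function Estimate}\label{sec-red}

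Let $N\ge4$ be a power of $2$ with $T\le N^2\lesssim T$. Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{m\in\bZ}\chi(\cdot-m)=1$, and put $\chi_j(\xi)=\chi(N(\arg\xi-\phi_j)/2\pi)$. Fix a Schwartz function $\eta$ with spectrum in $[-1,1]$ and $|\eta|\ge1$ on $[-1,1]$. Then
\begin{equation}\label{eq-fj}
f_j(x,t)=\eta(t/N^2)\,e^{it|D|}\chi_j(D)g(x)
\end{equation}
belongs to $L^4(\bR^3)$ and has spectrum in $\theta_j$. In view of Theorem \ref{thm-sq}, Proposition \ref{prop-unit} will follow from
\begin{equation}\label{eq-Sg}
\|S\|_4^4\lesssim N^2\ln N\,\|g\|_4^4 .
\end{equation}

For a dyadic interval $I\subset\{0,\dots,N-1\}$ with $|I|=M$, let $e_I,e_I^\perp$ be the vectors $e_j,e_j^\perp$ for its first element $j$. Define a symmetric linear map $L_I$ and a weight $W_I$ on $\bR^2$ by
$$L_Ie_I=M^2e_I,\qquad L_Ie_I^\perp=MNe_I^\perp,\qquad W_I(x)=(\det L_I)^{-1}\langle L_I^{-1}x\rangle^{-4}.$$
The following is a variant of \cite[Lemma 1.4]{GWZ20}. We derive it from the two-point count in Section \ref{sec-overlap}.

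\begin{prop}\label{prop-env}
Let $N$ be a power of $2$, and let $f_j\in L^4$ have spectrum in $\theta_j$. Then
$$\|S\|_4^4\lesssim\sum_{I\ \mathrm{dyadic}}\int_{\bR}\|S_I^2(\cdot,t)*W_I\|_{L^2(\bR^2)}^2\,dt .$$
\end{prop}

There are $1+\log_2N$ lengths $M$. So for \eqref{eq-Sg} it is enough to show, for each $M$ and $t$, that
\begin{equation}\label{eq-level}
\sum_{|I|=M}\|S_I^2(\cdot,t)*W_I\|_2^2\lesssim|\eta(t/N^2)|^4\langle t/N^2\rangle^8\|g\|_4^4 .
\end{equation}
Take $\tilde\beta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and consider the sublinear operator
$$Vg(x,I)=\Big(\sum_{j\in I}\big|e^{it|D|}\chi_j(D)\tilde\beta(|D|)g\big|^2*W_I(x)\Big)^{1/2},\qquad |I|=M .$$
We use counting measure in $I$. Plancherel's theorem gives $\|Vg\|_2\lesssim\|g\|_2$. By the Marcinkiewicz theorem, \eqref{eq-level} is then a consequence of
\begin{equation}\label{eq-Vinf}
\|Vg\|_\infty\lesssim\langle t/N^2\rangle^2\|g\|_\infty .
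\end{equation}

To prove \eqref{eq-Vinf}, fix $I$. After a translation by $te_I$, the symbols which occur are
$$m_j(\xi)=e^{it(|\xi|-\xi\cdot e_I)}\chi_j(\xi)\tilde\beta(|\xi|),\qquad j\in I .$$
Use the coordinates $\xi_1=\xi\cdot e_I$, $\xi_2=\xi\cdot e_I^\perp$, and put $\sigma=M/N$. On the support of $m_j$ the angle between $\xi$ and $e_I$ is $O(\sigma)$. So for $1\le|\alpha|\le2$,
$$|\partial^\alpha(|\xi|-\xi_1)|\lesssim\sigma^{2-\alpha_2},\qquad|\partial^\alpha\arg\xi|\lesssim\sigma^{1-\alpha_2}.$$
Composition with $L_I^{-1}$ multiplies the derivative $\partial^\alpha$ by $\sigma^{\alpha_2}M^{-2|\alpha|}$. After this composition the derivatives of $t(|\xi|-\xi_1)$ are $O(|t|/N^2)$, and those of $N\arg\xi$ are $O(1)$. Hence $\tilde m_j=m_j\circ L_I^{-1}$ satisfies
\begin{equation}\label{eq-symbol}
|\partial^\alpha\tilde m_j|\lesssim\langle t/N^2\rangle^2,\qquad|\alpha|\le2 .
\end{equation}
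The supports of the $\tilde m_j$ have bounded overlap. By the Leibniz rule, the map $(h_j)\mapsto\sum_j\overline{\tilde m_j}\,h_j$ is bounded from $\ell^2(H^2)$ to $H^2$ with norm $O(\langle t/N^2\rangle^2)$. The dual statement is
$$\sum_{j\in I}\int|\tilde m_j(D)G(y)|^2\langle y\rangle^{-4}dy\lesssim\langle t/N^2\rangle^4\int|G(y)|^2\langle y\rangle^{-4}dy .$$
With $G(y)=g(x+L_Iy)$ this gives \eqref{eq-Vinf}. The reduction is complete.

\section{Square Function Estimate}\label{sec-sq}

In this section we reduce Theorem \ref{thm-bil} and the upper bound in Theorem \ref{thm-sq} to Propositions \ref{prop-sum} and \ref{prop-diff} below. They describe the overlap of the sums and of the differences of the planks.

Split each of $[0,N/2)$ and $[N/2,N)$ into residue classes modulo $K$. By the triangle inequality, it is enough to prove \eqref{eq-dec} and the upper bound in Theorem \ref{thm-sq} for one of these $2K$ classes. Each is a sparse set of diameter less than $N/2$.

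\begin{prop}\label{prop-sum}
Let $a,b,c,d$ belong to a sparse set, and suppose that $\theta_a+\theta_c$ meets $\theta_b+\theta_d$. Then $\Pi(a,b,c,d)<0$, or $(a,c)=(b,d)$, or $(a,c)=(d,b)$.
\end{prop}

For the differences we use the Whitney decomposition, as in \cite{TVV98} and \cite{TV00}. For dyadic intervals $I,J$ of the same length, write $I\sim J$ if they are not adjacent but their parents are distinct and adjacent. Each $I$ has at most three such partners, and $|a-b|\simeq|I|$ on $I\times J$. Each pair $(a,b)$ with $|a-b|\ge2$ lies in exactly one $I\times J$ with $I\sim J$.

\begin{prop}\label{prop-diff}
Let $\Lambda$ be sparse, of diameter less than $N/2$. Then each point of $\bR^3$ lies in $O(1)$ of the sets
$$\Theta_{I,J}=\bigcup_{a\in I\cap\Lambda,\ b\in J\cap\Lambda}(\theta_a-\theta_b),\qquad I\sim J .$$
\end{prop}

\begin{prf}[Proof of Theorem \ref{thm-bil}]
Consider a family indexed by a sparse set. By Proposition \ref{prop-sum} it has the crossing property, and $[a,b,c,a]=0$ unless $b=c$. The latter gives $\int|f_a|^2|R_a|^2=\sum_{c\ne a}\int|f_a|^2|f_c|^2$. So \eqref{eq-area} becomes
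\begin{equation}\label{eq-exact}
4\int\cA^2=\sum_{a\ne c}\int|f_a|^2|f_c|^2\le\|S\|_4^4 .
\end{equation}
By \eqref{eq-polar} and \eqref{eq-exact},
\begin{equation}\label{eq-bil2}
\|f_If_J\|_2\le2^{-1/2}\|S_{I\cup J}\|_4^2\le2^{-1/2}\big(\|S_I\|_4^2+\|S_J\|_4^2\big).
\end{equation}
Multiply the $f_a$, $a\in I$, by $s>0$ and the $f_b$, $b\in J$, by $s^{-1}$. Optimizing in $s$ gives \eqref{eq-bil}.

For \eqref{eq-dec} we subdivide according to mass, as in Christ--Kiselev \cite{CK01}. Discard the zero functions, put $\mu_j=\|f_j\|_4^2$, and normalize $\sum\mu_j=1$. Attach to $j$ the point $x_j=\sum_{i<j}\mu_i+\mu_j/2\in(0,1)$. For a half-open dyadic interval $\Delta\subset[0,1)$, let $\Delta^+$ and $\Delta^-$ be the sets of $j$ with $x_j$ in its right and left halves, and let $\mu(\Delta)=\sum_{x_j\in\Delta}\mu_j$. Then
$$|f|^2=S^2+2\re\sum_{l\ge0}\ \sum_{|\Delta|=2^{-l}}f_{\Delta^+}\overline{f_{\Delta^-}} .$$
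If $\Delta$ contains at least two of the $x_j$, then the extreme ones are at least $\mu(\Delta)/2$ apart, so $\mu(\Delta)\le2^{1-l}$. Also $\|f_{\Delta^+}f_{\Delta^-}\|_2\le\mu(\Delta)$ by \eqref{eq-bil2} and Minkowski's inequality. By \eqref{eq-orth}, the $l$-th inner sum has $L^2$ norm at most $2^{(1-l)/2}$. Since $\|S^2\|_2\le1$, summation in $l$ gives \eqref{eq-dec}.
\end{prf}

\begin{prf}[Proof of the upper bound in Theorem \ref{thm-sq}]
Let $f_j=0$ outside a sparse set $\Lambda$ of diameter less than $N/2$. Then
$$|f|^2=S^2+\sum_{I\sim J}f_I\overline{f_J},$$
and $f_I\overline{f_J}$ has spectrum in $\Theta_{I,J}$. By Proposition \ref{prop-diff}, Plancherel's theorem and \eqref{eq-bil},
$$\Big\|\sum_{I\sim J}f_I\overline{f_J}\Big\|_2^2\lesssim\sum_{I\sim J}\|S_I\|_4^2\|S_J\|_4^2\lesssim\sum_{2^k\le N}\ \sum_{|I|=2^k}\|S_I\|_4^4\lesssim\ln N\,\|S\|_4^4 .$$
Hence $\|f\|_4^4\lesssim\ln N\,\|S\|_4^4$.
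\end{prf}

The use of a sum of squares with order-dependent signs, followed by a dyadic subdivision, has a combinatorial precedent in the work of Marcus and Tardos \cite{MT06} on intersection reverse sequences. We have not seen the identity \eqref{eq-exact} in the literature.

\section{Overlap estimates}\label{sec-overlap}

For $\zeta=(\xi,\tau)$ and $\zeta'=(\xi',\tau')$ put $B(\zeta,\zeta')=\tau\tau'-\xi\cdot\xi'$ and $Q(\zeta)=B(\zeta,\zeta)$. If $\zeta\in\theta_a$ and $\zeta'\in\theta_b$, then
$$B(\zeta,\zeta')=|\xi||\xi'|\big(1-\cos\angle(\xi,\xi')\big)+O(N^{-2}).$$
So, if $K$ is large, we have with constants independent of $K$
\begin{equation}\label{eq-B}
|B(\zeta,\zeta')|\lesssim N^{-2}\ \mbox{ if }a=b,\qquad B(\zeta,\zeta')\simeq d(a,b)^2N^{-2}\ \mbox{ if }d(a,b)\ge K .
\end{equation}

We first record the two-point count. It is the flat case of the estimate from \cite{ST05} on which \cite{WF07} is based, with $\zeta$ as the difference of the two points. We include the short proof.

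\begin{lem}\label{lem-two}
For $\zeta=(\xi,\tau)$ and $h>0$, let
$$E_h(\zeta)=\{\phi:\ |\tau-\xi\cdot e(\phi)|\le h\},\qquad\sigma_h(\zeta)=\Big(1+\frac{|\tau|}{h}+\frac{|Q(\zeta)|}{h^2}\Big)^{-1/2}.$$
Then $E_h(\zeta)$ consists of at most two arcs, each of length $O(\sigma_h(\zeta))$. For $\phi\in E_h(\zeta)$,
\begin{equation}\label{eq-two}
|\xi\cdot e(\phi)|\lesssim h\,\sigma_h(\zeta)^{-2},\qquad|\xi\cdot e^\perp(\phi)|\lesssim h\,\sigma_h(\zeta)^{-1}.
\end{equation}
\end{lem}

\begin{prf}
There are at most two arcs, since $\xi\cdot e(\phi)$ is monotone on each of two half circles. Let $\phi\in E_h(\zeta)$, $p=\xi\cdot e(\phi)$ and $q=\xi\cdot e^\perp(\phi)$. Then
\begin{equation}\label{eq-pq}
|\tau-p|\le h,\qquad Q(\zeta)=(\tau-p)(\tau+p)-q^2,
\end{equation}
which gives \eqref{eq-two}.

Now let $\phi$ be the midpoint of an arc of length $\ell>0$ in $E_h(\zeta)$, and put $s=\ell/4\le\pi/2$. Then $|\tau-p\cos s\pm q\sin s|\le h$ for both signs. It follows that $|q|\sin s\le h$ and $|p|(1-\cos s)\le2h$. By \eqref{eq-pq}, $|\tau|\lesssim h\ell^{-2}$ and $|Q(\zeta)|\lesssim h^2\ell^{-2}$. Thus $\ell\lesssim\sigma_h(\zeta)$.
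\end{prf}

\begin{prf}[Proof of Proposition \ref{prop-env}]
The spectrum of $|f_j|^2$ lies in $\theta_j-\theta_j$. Let $\zeta=(\xi,\tau)$ be a point of this set. Since $(e_j,1)\in\theta_j$, \eqref{eq-B} gives
$$|\tau-\xi\cdot e_j|\le h:=CN^{-2},\qquad|Q(\zeta)|\lesssim N^{-2},$$
and clearly $|\tau|\lesssim1$. Thus $\phi_j\in E_h(\zeta)$ and $N^{-1}\lesssim\sigma_h(\zeta)\le1$. Let $M=M(\zeta)\in[1,N]$ be the least power of $2$ with $M\ge N\sigma_h(\zeta)$, so that $M\simeq N\sigma_h(\zeta)$.

By Lemma \ref{lem-two}, only $O(1)$ dyadic intervals $I$ of length $M$ contain an index $j$ with $\zeta\in\theta_j-\theta_j$. For such $I$ and $j$, \eqref{eq-two} reads
$$|\xi\cdot e_j|\lesssim M^{-2},\qquad|\xi\cdot e_j^\perp|\lesssim(MN)^{-1}.$$
These bounds survive a rotation of the frame by $O(M/N)$, so $|L_I\xi|\le C_1$ for an absolute constant $C_1$. Consequently, almost everywhere,
$$|\widehat{S^2}(\zeta)|^2\lesssim\sum_{I\ \mathrm{dyadic}}{\bf 1}_{\{|L_I\xi|\le C_1\}}|\widehat{S_I^2}(\zeta)|^2 .$$
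Take a Schwartz function $\Phi$ on $\bR^2$ with $\hat\Phi=1$ on $\{|\xi|\le C_1\}$. The kernel of the multiplier $\hat\Phi(L_I\xi)$ is $O(W_I)$, and $S_I^2\ge0$. So Plancherel's theorem finishes the proof.
\end{prf}

\begin{prf}[Proof of Proposition \ref{prop-sum}]
Let $\zeta_i=(\xi_i,\tau_i)$, $i=1,2,3,4$, lie in $\theta_a,\theta_b,\theta_c,\theta_d$ respectively, with $\zeta_1+\zeta_3=\zeta_2+\zeta_4$.

Suppose first that $\Pi=0$. By the symmetries $a\leftrightarrow c$ and $b\leftrightarrow d$, we may assume $a=b$. From $Q(\zeta_1-\zeta_2)=Q(\zeta_4-\zeta_3)$ and \eqref{eq-B} we get $|B(\zeta_3,\zeta_4)|\lesssim N^{-2}$. For large $K$, \eqref{eq-B} then forces $c=d$.

It remains to exclude $\Pi>0$. In that case some closed arc with endpoints $\phi_a,\phi_c$ contains neither $\phi_b$ nor $\phi_d$. Extend it by $2\pi/N$ at both ends to an arc $[\psi-\alpha,\psi+\alpha]$. The new arc contains $\arg\xi_1$ and $\arg\xi_3$. Its distance from $\arg\xi_2$ and $\arg\xi_4$ is at least $\nu=2\pi(K-2)/N$. In particular $\alpha+\nu\le\pi$, and
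$$\begin{array}{ll}
\xi_i\cdot e(\psi)\ge(\cos\alpha-CN^{-2})\,\tau_i, & i=1,3,\\[2pt]
\xi_i\cdot e(\psi)\le(\cos(\alpha+\nu)+CN^{-2})\,\tau_i, & i=2,4,
\end{array}$$
with $C$ independent of $K$. Adding these in pairs and using $\tau_1+\tau_3=\tau_2+\tau_4>0$, we find
$$2CN^{-2}\ge\cos\alpha-\cos(\alpha+\nu)\ge2\sin^2(\nu/2)\gtrsim K^2N^{-2}.$$
This is false for large $K$.
\end{prf}

\begin{prf}[Proof of Proposition \ref{prop-diff}]
Let $\zeta=(\xi,\tau)=\zeta_1-\zeta_2$, where $\zeta_1\in\theta_a$, $\zeta_2\in\theta_b$, $a\in I\cap\Lambda$, $b\in J\cap\Lambda$ and $I\sim J$. Put $\sigma=|I|/N$. We have $d(a,b)=|a-b|\simeq|I|$ and $d(a,b)\ge K$. For large $K$, \eqref{eq-B} gives
$$-Q(\zeta)=2B(\zeta_1,\zeta_2)+O(N^{-2})\simeq\sigma^2 .$$
This is the last condition on $K$. It leaves $O(1)$ possible lengths $|I|$ for a given $\zeta$.

Fix one such length. By \eqref{eq-B} again,
$$|\tau-\xi\cdot e_a|=\big|B(\zeta_1,(e_a,1))-B(\zeta_2,(e_a,1))\big|\le h:=C\sigma^2 .$$
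So $\phi_a\in E_h(\zeta)$. By Lemma \ref{lem-two}, this set consists of at most two arcs of length $\lesssim h|Q(\zeta)|^{-1/2}\simeq\sigma$. Hence there are $O(1)$ choices of $I$, and at most three choices of $J$ for each.
\end{prf}

\section{$L^4$ estimate for radial wave packet}\label{sec-radial}

It remains to prove the lower bounds. The examples are of the familiar focusing type, and we claim no novelty for them. Fix a nonzero $\beta\in C_c^\infty(\frac12,2)$ with $\beta\ge0$. With $\chi_j$ as in Section \ref{sec-red}, put
$$\Psi_j(x,t)=\int e^{i(x\cdot\xi+t|\xi|)}\chi_j(\xi)\beta(|\xi|)\,d\xi,\qquad\Psi=\sum_j\Psi_j .$$
The $\Psi_j$ are the rotations of one wave packet, so $\Psi$ is a radial wave packet in the sense of \cite{WF07}. We have $\Psi=2\pi\int J_0(r|x|)e^{itr}\beta(r)r\,dr$. The asymptotic expansion of the Bessel function $J_0$ gives constants $c_0,C_0>0$ such that
\begin{align}
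|\Psi(x,t)|&\lesssim\langle x\rangle^{-1/2}\langle|x|-|t|\rangle^{-10}\quad\mbox{for all }(x,t),\label{eq-up}\\
|\Psi(x,t)|&\gtrsim|x|^{-1/2}\quad\mbox{if }|x|\ge C_0,\ \big|t-|x|\big|\le c_0 .\label{eq-low}
\end{align}

\begin{prf}[Proof of the lower bound in Theorem \ref{thm-sq}]
Since $\fS(N)\ge1$, we may assume that $N$ is large. Let $f_j=\eta(t/N^2)\Psi_j$, with $\eta$ as in \eqref{eq-fj}. Its spectrum lies in $\theta_j$. By \eqref{eq-low},
$$\|f\|_4^4\gtrsim\int_{C_0\le|x|\le N^2/2}|x|^{-2}dx\gtrsim\ln N .$$
The bound \eqref{eq-symbol} with $M=1$ holds for any $N$, and with $\beta$ in place of $\tilde\beta$. Two integrations by parts therefore give
$$|f_j(x,t)|^2\lesssim N^{-2}\langle t/N^2\rangle^{-2}\langle x\cdot e_j+t\rangle^{-2}\langle x\cdot e_j^\perp/N\rangle^{-2}.$$
In particular $\int|f_a|^4\lesssim N^{-1}$. For $a\ne b$ we use the coordinates $x\cdot e_a+t$, $x\cdot e_b+t$ and $x\cdot e_a^\perp$. Their Jacobian has absolute value $1-\cos(\phi_a-\phi_b)\simeq d(a,b)^2N^{-2}$, so
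$$\int|f_a|^2|f_b|^2\lesssim N^{-1}d(a,b)^{-2}.$$
Summing in $a$ and $b$, we get $\|S\|_4^4\lesssim1$. Hence $\fS(N)^4\gtrsim\ln N$.
\end{prf}

\begin{prf}[Proof of the lower bound in Theorem \ref{thm-ls}]
Let $T$ be a large multiple of $4$, and let $\varepsilon_k$ be independent random signs. Put
$$g=\sum_{T/2\le k\le T}\varepsilon_k\Psi(\cdot,-k),\qquad\mbox{so that}\quad e^{it|D|}g=\sum_{T/2\le k\le T}\varepsilon_k\Psi(\cdot,t-k).$$
By \eqref{eq-up}, $\sum_k|\Psi(x,-k)|^2\lesssim T^{-1}\langle x/T\rangle^{-2}$. Khintchine's inequality then gives $\mathbb E\|g\|_4^4\lesssim1$.

Let $C_0\le|x|\le T/4$. The times $t\in[3T/4,T]$ for which $t-|x|$ is within $c_0$ of an integer in $[T/2,T]$ form a set of measure $\gtrsim T$. For these $t$, \eqref{eq-low} gives
$$\mathbb E|e^{it|D|}g(x)|^4\ge\Big(\sum_k|\Psi(x,t-k)|^2\Big)^2\gtrsim|x|^{-2}.$$
We integrate in $t$ and $x$, and conclude that for some choice of signs
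$$\int_{-T}^T\|e^{it|D|}g\|_4^4\,dt\gtrsim T\ln T\,\|g\|_4^4 .$$
After scaling, the constant in \eqref{eq-ls} is $\gtrsim(\ln\la)^{1/4}$ for $\la=T$.
\end{prf}

\end{document}
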